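\documentclass[12pt, oneside]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{mainthm}{Theorem \ref{thm:main}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{construction}[thm]{Construction}

\DeclareMathOperator{\Aut}{Aut}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}

\begin{document}

\title{Virtual specialness of $B(6)$ small-cancellation groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every finitely presented $B(6)$ small-cancellation group is virtually special, and hence linear and residually finite. This extends the theorem of Agol and Wise on $C'(\frac16)$ groups to a class containing non-hyperbolic groups. It applies to all groups acting geometrically on CAT(0) complexes of regular hexagons.
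\end{abstract}

\maketitle

\section{Introduction}
A group presentation satisfies the $B(6)$ condition if any three consecutive pieces occupy at most half of a relator. This holds whenever every piece $P$ in a relator $R$ has $|P|\leq\frac16|R|$, and so
$$C'(\tfrac16)\Rightarrow B(6)\Rightarrow C(6).$$
Finitely presented $C'(\frac16)$ groups are hyperbolic. In contrast, the $B(6)$ condition allows planes tiled by hexagons.

The question of which finitely presented small-cancellation groups are residually finite goes back to Schupp~\cite{Schupp}. Wise proved that $C'(\frac16)$ groups, and more generally hyperbolic $B(6)$ groups, are cocompactly cubulated~\cite{WiseB6}, so they are virtually special by Agol's theorem~\cite{Agol}. The same is true of $C'(\frac14)$-$T(4)$ groups. There the strictness of the inequality matters: Wise found a compact non-positively curved square complex whose fundamental group is not residually finite~\cite{WiseCSC}. For complexes of triangles even negative curvature is insufficient, by recent work of OpenAI and of Sandhu and Thom~\cite{OpenAI, SandhuThom}.

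A non-hyperbolic $B(6)$ group still acts properly on the cube complex constructed in~\cite{WiseB6}, but this action is not cocompact. Thus neither Agol's theorem nor its relatively hyperbolic extensions~\cite{GrovesManning, Reyes} can be applied to it. We show that nevertheless hexagons behave differently from squares and triangles.

\begin{mainthm}
Let $G$ act properly and cocompactly on a simply connected $B(6)$ complex. Then $G$ embeds in a virtually compact special group, which is torsion-free if $G$ is. In particular, $G$ virtually embeds in a right-angled Artin group, is linear over $\Z$, and is residually finite.
\end{mainthm}

This covers all finitely presented $B(6)$ groups. It also covers every group acting geometrically on a simply connected polygonal complex whose faces have at least $6$ sides and whose vertex links are simplicial graphs, since pieces in such a complex are single edges. By~\cite[Thm 1.3]{FisherSP}, it follows that the group algebra of a torsion-free finitely presented $B(6)$ group over any field embeds in a division ring. We use the metric hypothesis throughout, and we do not settle Schupp's question for arbitrary $C(6)$ or $C(7)$ groups.

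\subsection{Proof strategy}
Consider first $\Z^2$ acting on the hexagonal tiling of the plane. The walls form three parallel families, and the dual cube complex is $\mathbb R^3$. The action preserves the height $x_1+x_2+x_3$, so it is not cocompact. It becomes cocompact once we adjoin a translation in the direction $(1,1,1)$.

We show that in general this is the only way in which cocompactness fails. A hexagonal plane is determined by any two of its adjacent cells (Corollary~\ref{cor:flats}), and $G$ is hyperbolic relative to the stabilisers of these planes (Proposition~\ref{prop:relhyp}). Each plane contributes a product of three chains of cubes to the dual cube complex. These products contain all but finitely many orbits of cubes, and they meet each other only at bounded height (Proposition~\ref{prop:ends}). We may therefore adjoin a long translation to each of them. The result is a cocompactly cubulated group containing $G$, to which the theorem of Groves--Manning and Reyes applies.

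Several of these steps have precedents. Wise proved that a non-hyperbolic $B(6)$ group contains $\Z^2$~\cite{WiseB6}, and observed that CAT(0) hexagonal complexes have isolated flats (see~\cite{Hruska}). Elsner proved relative hyperbolicity for systolic groups with isolated flats~\cite{Elsner}. Cocompactness relative to peripheral subgroups is studied in general in~\cite{HruskaWise}. The idea of closing up the quasiflats of a non-compact cube complex comes from Wise's work on sparse complexes~\cite{WiseBook}. We argue directly because we need an exact description of the non-cocompact part, before any separability is available.

\subsection{Structure of the paper}
Sections~\ref{sec:sc} and~\ref{sec:rh} collect what we need about small-cancellation complexes and relatively hyperbolic groups. Section~\ref{sec:flats} treats flats, and Section~\ref{sec:dual} describes the dual cube complex. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}.

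\section{Small-cancellation background}\label{sec:sc}

\subsection{$B(6)$ complexes}
Let $X$ be a combinatorial $2$-complex with immersed attaching maps. A \emph{piece} is a nontrivial path which lifts to boundary cycles of $2$-cells in two ways that do not differ by an isomorphism of boundary cycles over $X$. We say $X$ is \emph{$B(6)$} if each subpath of a boundary cycle $\partial R$ that is a concatenation of at most $3$ pieces has length at most $\frac12|\partial R|$. The universal cover of the presentation complex of a $B(6)$ presentation is an example.

From now on, $X$ is a simply connected $B(6)$ complex on which $G$ acts combinatorially, properly and cocompactly. A \emph{cell} will always mean a closed $2$-cell of $X$. We may assume that $X$ is not a point, and we make three equivariant modifications, each preserving the hypotheses. We identify cells having the same boundary cycle. We attach a bigon, with a new second edge, to each edge that lies in no cell. Finally, we subdivide each edge that is a piece into $2$ edges, and every other edge into $4$.

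Now the cells cover $X$, and have even boundary lengths, bounded by some $\ell$. Moreover, each piece of a cell $R$ is strictly shorter than $\frac12|\partial R|$. This is ensured by the subdivision if some edge of $R$ is not a piece, and by $B(6)$ otherwise.

Join the midpoints of antipodal edges in each cell by a diameter. A \emph{wall} is the union of the diameters in one class of the equivalence relation generated by sharing an endpoint. Let $W$ be the nerve of the cover of $X$ by cells. The vertices of $W$ are the cells, and $G$ acts properly and cocompactly on $W$. Recall that a simplicial complex is \emph{systolic} if it is flag, simply connected, and has no induced cycles of length $4$ or $5$.

\begin{lem}\label{lem:known}
The following hold.
\begin{enumerate}
\item Cells are embedded, and two distinct cells that intersect do so in a vertex or an arc~\cite{McCammondWise, WiseB6}.
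\item Each wall is an embedded tree, meets each cell in at most one diameter, and separates $X$ into two components, its \emph{halfspaces}~\cite{WiseB6}.
\item $W$ is systolic~\cite{WiseSixtolic, OsajdaPrytula}.
\end{enumerate}
\end{lem}

An \emph{arc of $R$} is a nonempty intersection $R\cap S$ with another cell, possibly a single vertex. We use $B(6)$ in the following form:
\begin{equation}\label{eq:B6}
\text{a connected union of three arcs of $R$ has length at most $\tfrac12|\partial R|$.}
\end{equation}
Since $W$ is flag, two neighbours $S,S'$ of $R$ are adjacent exactly when the arcs $R\cap S$ and $R\cap S'$ intersect.

\subsection{Systolic geometry}
By~\cite{JS}, the complex $W$ is contractible and has the following \emph{projection property}. If all vertices of a simplex $\sigma$ are at distance $k\geq1$ from a vertex $R$, then the vertices at distance $k-1$ from $R$ that are adjacent to all of $\sigma$ span a nonempty simplex. A full subcomplex is \emph{convex} if it contains every geodesic edge-path between its vertices. Nonempty convex subcomplexes are simply connected, as the projection property pushes loops towards a base vertex.

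A path $R_0R_1\cdots R_n$ in $W$ is \emph{straight at $R_i$} if $R_{i-1}$ and $R_{i+1}$ are at distance at least $3$ in the link of $R_i$. It is \emph{straight} if this holds for all $0<i<n$.

\begin{lem}\label{lem:straight}
A straight path is the unique geodesic between its endpoints.
\end{lem}

\begin{proof}
Measure distances from $R_0$. Suppose that $R_k$ is at distance $k$, and that $R_{k-1}$ is its only neighbour at distance $k-1$. By the projection property, each neighbour of $R_k$ at distance $k$ is adjacent to $R_{k-1}$. Hence $R_{k+1}$ is at distance $k+1$. A neighbour $S\neq R_k$ of $R_{k+1}$ at distance $k$ would be adjacent to $R_k$, and therefore to $R_{k-1}$, contradicting straightness. The lemma follows by induction.
\end{proof}

For a vertex $v$ in a disc diagram $D\to W$, let $\tau(v)$ be the number of triangles at $v$.

\begin{lem}\label{lem:disc}
Let $D\to W$ be a minimal area diagram for an embedded cycle $\gamma$. Then $D$ is a disc, and
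\begin{equation}\label{eq:GB}
\sum_{v\notin\partial D}(6-\tau(v))+\sum_{v\in\partial D}(3-\tau(v))=6.
\end{equation}
If $\gamma$ is straight at $v$, then $\tau(v)\geq3$. If $v$ is interior, then $\tau(v)\geq6$, and when equality holds the link of $v$ maps onto an induced $6$-cycle.
\end{lem}

\begin{proof}
Equation~\eqref{eq:GB} is the combinatorial Gauss--Bonnet formula, and the assertion about boundary vertices is immediate. Since $W$ is systolic, a closed path of length $d\leq6$ has area at most $d-2$ unless it is an induced $6$-cycle. Thus an interior vertex violating the last assertion could have its star replaced by a smaller diagram.
\end{proof}

\subsection{Carriers}
For a wall $\Lambda$, let $W_\Lambda$ be the full subcomplex of $W$ on the cells meeting $\Lambda$. For a halfspace $H$ of $\Lambda$, define $W_H\supseteq W_\Lambda$ in the same way. Distinct walls \emph{cross} if they meet a common cell. Equivalently, each halfspace of one meets each halfspace of the other.

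\begin{lem}\label{lem:carrier}
Any two vertices of $W_\Lambda$ are joined by a straight path in $W_\Lambda$, whose consecutive cells share an edge meeting $\Lambda$. Each interior vertex of this path separates its endpoints in $W_\Lambda$. Both $W_\Lambda$ and $W_H$ are convex.
\end{lem}

\begin{proof}
List the cells along the arc of $\Lambda$ joining the two diameters. The neighbours of a cell in this list contain antipodal edges of it, so the path is straight by~\eqref{eq:B6}. By Lemma~\ref{lem:straight}, $W_\Lambda$ is convex, and any two adjacent vertices of $W_\Lambda$ share an edge meeting $\Lambda$. The separation statement follows, since $\Lambda$ is a tree. Finally, a path can leave or enter $W_H$ only at a vertex of $W_\Lambda$.
\end{proof}

\section{Relatively hyperbolic background}\label{sec:rh}
We write $\|\cdot\|$ for the $\ell^1$-norm of an integral cellular chain. We will use the following three results.

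\begin{thm}[Mart\'inez-Pedroza \cite{MP}]\label{thm:MP}
Let $G$ act cocompactly on a simply connected $2$-complex, with finite edge stabilisers and finitely generated vertex stabilisers. Suppose there is $K$ such that every $1$-cycle $z$ bounds a $2$-chain of norm at most $K\|z\|$. Then $G$ is hyperbolic relative to the infinite stabilisers of a set of orbit representatives of vertices.
\end{thm}

\begin{thm}[Dahmani \cite{Dahmani}]\label{thm:Dahmani}
Let $G$ be hyperbolic relative to $P_1,\dots,P_s$, and let $P_1$ embed in a finitely generated group $A$. Then $G*_{P_1}A$ is hyperbolic relative to $A,P_2,\dots,P_s$.
\end{thm}

\begin{thm}[Agol, Groves--Manning, Reyes \cite{Agol, GrovesManning, Reyes}]\label{thm:special}
A group that is hyperbolic relative to virtually abelian subgroups, and acts properly and cocompactly on a CAT(0) cube complex, is virtually compact special.
\end{thm}

\section{Flats}\label{sec:flats}

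\subsection{Rigidity of hexagons}
An arc of $R$ is \emph{maximal} if it has positive length and is not properly contained in another arc of $R$.

\begin{lem}\label{lem:hexagon}
Let $S_1,\dots,S_6$ be an induced cycle in the link of $R$, and let $I_i=R\cap S_i$, with indices modulo $6$.
\begin{enumerate}
\item\label{it:sides} The $I_i$ are maximal arcs, they cover $\partial R$, and consecutive ones meet in a single point. The antipodal map sends $I_i$ to $I_{i+3}$.
\item\label{it:opposite} The path $S_1RS_4$ is straight.
\item\label{it:fan} If $S_1TT'S_4$ is a path in the link of $R$, then $(R\cap T,R\cap T')$ equals $(I_2,I_3)$ or $(I_6,I_5)$.
\end{enumerate}
\end{lem}

\begin{proof}
The intersection graph of a family of intervals in a line is never a $6$-cycle, so the $I_i$ cover $\partial R$. Each has positive length, since it meets two disjoint arcs. By~\eqref{eq:B6}, the sets $I_1\cup I_2\cup I_3$ and $I_4\cup I_5\cup I_6$ have length exactly $\frac12|\partial R|$ and share no edge. The same holds after rotating the indices. An arc properly containing $I_1$ would violate~\eqref{eq:B6} together with either $I_2,I_3$ or $I_6,I_5$. This proves~\eqref{it:sides}. Since $I_1$ and $I_4$ contain antipodal edges, \eqref{it:opposite} follows from~\eqref{eq:B6}.

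Let $J=R\cap T$ and $J'=R\cap T'$. The connected set $J\cup J'$ meets $I_1$ and $I_4$, so by symmetry we may assume it contains $I_2\cup I_3$. Applying~\eqref{eq:B6} to $I_1\cup J\cup J'$ and to $J\cup J'\cup I_4$ gives $J\cup J'=I_2\cup I_3$. Hence $J\supseteq I_2$ or $J'\supseteq I_3$. In either case, maximality forces $J=I_2$ and $J'=I_3$.
\end{proof}

Let $\T$ be the equilateral triangulation of the plane. Its vertices are the triples $(a_1,a_2,a_3)\in\Z^3$ with sum $0$. A \emph{row of direction $i$} is a line $a_i=j$ with $j\in\Z$. The distance between two vertices is the largest difference between their coordinates. Let $B_r$ be a ball of radius $r$ in $\T$.

\begin{defn}
A \emph{flat} is a simplicial map $\T\to W$ sending the link of every vertex onto an induced $6$-cycle. A \emph{patch of radius $r$} is a simplicial map $B_r\to W$ with this property at the vertices of $B_{r-1}$.
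\end{defn}

The rows of a flat are straight by Lemma~\ref{lem:hexagon}. Two vertices of $\T$ either lie on a row, or are joined to a third vertex along two different rows. Thus flats are injective by Lemma~\ref{lem:straight}. We identify a flat with its image $E$, a subcomplex of $W$. For $R\in E$, we call the arcs $I_1,\dots,I_6$ the \emph{sides} of $R$ in $E$.

Let $f\colon D\to W$ be a map of a triangulated surface sending triangles to triangles. A vertex $v$ of $D$ is \emph{regular} if, for each triangle $vuw$, the arcs $f(v)\cap f(u)$ and $f(v)\cap f(w)$ are maximal in $f(v)$ and meet in a single point. By Lemma~\ref{lem:hexagon}, a vertex is regular if its link is a $6$-cycle mapping onto an induced $6$-cycle. A boundary vertex $v$ is regular if $\tau(v)=3$ and its two boundary edges map to consecutive edges in a row of a flat.

\begin{lem}[Propagation]\label{lem:propagate}
Let $uvw$ be a triangle of $D$ with $u$ and $v$ regular. If $f(uv)$ is an edge of a flat $E$, then $f(uvw)$ is a triangle of $E$.
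\end{lem}

\begin{proof}
Let $R,S,T'$ be the images of $u,v,w$. Their intersection is an endpoint $x$ of $R\cap S$. Let $RST$ be the triangle of $E$ with $x\in T$. The arcs $R\cap T$ and $R\cap T'$ are maximal in $R$ and leave $x$ in the same direction, so they are equal. Likewise $S\cap T=S\cap T'$. Thus $T'$ contains two sides of $T$. Since sides are maximal, $T'=T$.
\end{proof}

\begin{cor}\label{cor:flats}
Distinct flats have no common edge. There are finitely many orbits of flats, and the stabiliser of each is virtually $\Z^2$ and acts cocompactly on it. There is $r_0\geq1$ such that every patch of radius $r_0$ sends each edge at its centre into a flat.
\end{cor}

\begin{proof}
The first statement follows from Lemma~\ref{lem:propagate}. Consequently, an element of $G$ sending an edge of $E$ to an edge of $E'$ sends $E$ to $E'$. The second statement follows because $G$ acts properly with finitely many orbits of edges. By local finiteness, an edge occurring at the centre of arbitrarily large patches lies in a flat. The other edges form finitely many orbits, and this gives $r_0$.
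\end{proof}

Let $E_1,\dots,E_s$ represent the orbits of flats, and let $P_1,\dots,P_s$ be their stabilisers. We allow $s=0$.

\subsection{Relative hyperbolicity}
A \emph{segment} is an edge of $W$ or a nontrivial subpath of a row of a flat. We regard paths as $1$-chains when convenient.

\begin{lem}\label{lem:polygon}
There is a constant $K$ such that every closed path $\gamma$ made of $k\geq2$ segments can be written as $\gamma=\partial c+\sum_E z_E$, where $\|c\|\leq K(k-2)$ and each $z_E$ is a $1$-cycle in the flat $E$.
\end{lem}

\begin{proof}
If $k=2$, then $\gamma=0$ as a chain by Lemma~\ref{lem:straight}. If $\gamma$ repeats a vertex, it splits into two shorter closed paths with $k_1,k_2\geq2$ segments, where $k_1+k_2\leq k+2$. By induction on length, it suffices to treat embedded cycles with $k\geq3$.

Let $D\to W$ be a minimal area diagram for $\gamma$. Call a vertex of $D$ \emph{singular} if it is an endpoint of one of the $k$ segments, or contributes a nonzero term to~\eqref{eq:GB}. Each endpoint contributes at most $2$, and no other term is positive. So there are at most $3k$ singular vertices, and their valences sum to at most $20k$. The other vertices are regular and have valence at most $6$. Therefore the number of triangles having a vertex within distance $r_0+1$ of a singular vertex is bounded by a constant multiple of $k$, and hence of $k-2$. Let $c$ be the sum of their images.

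It remains to show that any other triangle maps into a flat. Let $v$ be one of its vertices, so all vertices within distance $r_0+1$ of $v$ are nonsingular. Suppose first that $v$ is at distance greater than $r_0$ from $\partial D$. Developing $B_{r_0}$ into $D$ around $v$ gives a patch, and we conclude by Corollary~\ref{cor:flats} and Lemma~\ref{lem:propagate}. Otherwise, a path of length at most $r_0$ joins some $u\in\partial D$ to $v$. As $u$ is interior to a segment, the boundary edges at $u$ map into a flat $E$. Applying Lemma~\ref{lem:propagate} around the successive vertices of the path shows that their stars all map into $E$.
\end{proof}

\begin{prop}\label{prop:relhyp}
$G$ is hyperbolic relative to $P_1,\dots,P_s$.
\end{prop}

\begin{proof}
Attach to the $2$-skeleton of $W$ a cone over the $1$-skeleton of each flat. We apply Theorem~\ref{thm:MP} to this complex. It suffices to fill an embedded cycle $z$, say of length $n$. Write $z=\gamma_0+\sum\kappa_E$, where $\gamma_0$ lies in $W$ and $\kappa_E$ consists of the edges of $z$ at the cone-vertex of $E$. Replace each nonzero $\kappa_E$ by a path $\gamma_E$ in $E$ with the same endpoints, made of at most $2$ segments, and put $\gamma_E=0$ otherwise. Lemma~\ref{lem:polygon} gives
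$$\gamma_0-\partial c=\sum_E(z_E-\gamma_E),\qquad \|c\|\leq Kn.$$
Distinct flats share no edge, so $\sum\|z_E-\gamma_E\|\leq(3K+1)n$. Now $z-\partial c$ is the sum of the cycles $\kappa_E+z_E-\gamma_E$, and each of these bounds the cone over $z_E-\gamma_E$. Thus $z$ bounds a chain of norm at most $(4K+1)n$.
\end{proof}

\section{The dual cube complex}\label{sec:dual}
Let $C$ be the CAT(0) cube complex dual to the walls of $X$~\cite{Sageev}. A $0$-cube is a choice of one halfspace for each wall, such that any two chosen halfspaces meet and all but finitely many contain a given vertex of $X$. Two $0$-cubes are joined by an edge \emph{dual to $\Lambda$} if they differ only at $\Lambda$. The walls dual to the edges of a cube pairwise cross, and a maximal cube is determined by these walls.

The next lemma is due to Wise~\cite{WiseB6}. We include a short proof.

\begin{lem}\label{lem:proper}
$G$ acts on $C$ with finite stabilisers.
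\end{lem}

\begin{proof}
It suffices to show that the end cells of a geodesic $R_0\cdots R_k$ in $W$ are separated by $k-1$ walls, for then the orbit maps of $G$ on $C$ are proper. Fix $0<i<k$. The arcs $R_i\cap R_{i\pm1}$ are disjoint. Name them $p,q$ and name the gaps between them $g,g'$, so that $|q|\leq|p|$ and $|g|\leq|g'|$. Then $|g|+|q|\leq\frac12|\partial R_i|$ and $|p|<\frac12|\partial R_i|$. Hence the edge of $g$ next to $p$ is antipodal to an edge of $g'$. By Lemma~\ref{lem:carrier}, the wall through these edges misses $R_{i\pm1}$, and so by convexity it misses every $R_j$ with $j\neq i$. It therefore separates $R_0$ from $R_k$, and different values of $i$ give different walls.
\end{proof}

\subsection{Walls of a flat}
A \emph{wall of $E$} is a wall meeting some cell of $E$. Since opposite sides are antipodal, such a wall runs along an entire row of $E$.

\begin{lem}\label{lem:rows}
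A wall running along the row $a_i=j$ separates the cells of $E$ with $a_i<j$ from those with $a_i>j$. Two distinct walls of $E$ cross if and only if their rows intersect.
\end{lem}

\begin{proof}
Let $\Lambda,\Lambda'$ run along neighbouring parallel rows $(A_k)$ and $(A'_k)$, indexed so that $A_k$ is adjacent to $A'_{k-1}$ and $A'_k$. Suppose both walls meet a cell $S$. By Lemmas~\ref{lem:straight} and~\ref{lem:carrier}, for large $k$ the unique geodesics from $S$ to $A_k$ and $A'_k$ end along these rows. They have lengths $k+c$ and $k+c'$ for constants $c,c'$. If $c'\leq c$, then a geodesic from $S$ to $A_k$ ends with the edge $A'_{k-1}A_k$. If $c'>c$, then a geodesic from $S$ to $A'_k$ ends with $A_kA'_k$. Both are impossible.

Thus $\Lambda$ is disjoint from the cells and the walls of the two neighbouring rows. These rows lie in opposite halfspaces of $\Lambda$, as one sees in any cell $A_k$. By induction, the halfspaces of walls in successive parallel rows are nested, and both statements follow.
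\end{proof}

\begin{lem}\label{lem:three}
Let $\Lambda,\Lambda',\Lambda''$ be walls of both $E$ and $E'$. Suppose that in $E$ the rows of $\Lambda',\Lambda''$ are parallel, at distance at least $3$, and transverse to the row of $\Lambda$. Then $E=E'$. In particular, distinct flats share at most $19$ cells.
\end{lem}

\begin{proof}
In $E$, choose consecutive cells $R,S$ in the row of $\Lambda$, strictly between the other two rows. Neither meets $\Lambda'$ or $\Lambda''$. By Lemma~\ref{lem:carrier}, each of them separates the connected subcomplexes $W_\Lambda\cap W_{\Lambda'}$ and $W_\Lambda\cap W_{\Lambda''}$ in $W_\Lambda$. The row of $\Lambda$ in $E'$ meets both subcomplexes by Lemma~\ref{lem:rows}, so it contains $R$ and $S$. Being a geodesic, it contains the edge $RS$, and so $E=E'$.

Every wall through a common cell is a wall of both flats. Two common cells at distance at least $3$ in $E$ would therefore provide such a triple. Hence the common cells of distinct flats lie in a copy of $B_2$, which has $19$ vertices.
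\end{proof}

Let $C(E)\subseteq C$ be the convex subcomplex whose $0$-cubes choose, for each wall that is not a wall of $E$, the halfspace containing the cells of $E$. It is the cube complex dual to the walls of $E$. By Lemma~\ref{lem:rows},
$$C(E)=L_1\times L_2\times L_3,$$
where $L_i$ is a bi-infinite chain of cubes joined at opposite corners. There is one cube for each row of direction $i$, and its dimension, which is at most $\ell$, is the number of walls along that row.

Define $a_i\colon L_i\to\mathbb R$ as follows. On the cube of the row $a_i=j$, it is the affine function that increases from $j-\frac12$ to $j+\frac12$ and changes by the same amount along each edge. The \emph{height} on $C(E)$ is
$$h_E=a_1+a_2+a_3.$$
It changes by at most $1$ along an edge. A symmetry of $\T$ has the form $a_i\mapsto\varepsilon a_{\pi(i)}+c_i$, where $\varepsilon=\pm1$, $\pi$ is a permutation, and $\sum c_i=0$. Thus $|h_E|$ does not depend on the coordinates chosen for $E$.

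\subsection{Triangles of walls}
Let $T_n\subset\T$ be an equilateral triangle of side $n$ bounded by rows. Let $\Lambda_1,\Lambda_2,\Lambda_3$ be pairwise crossing walls. If they meet a common cell, we say that they have \emph{size} $0$. Otherwise, choose a shortest closed path $\alpha_1\alpha_2\alpha_3$ with $\alpha_i$ in $W_{\Lambda_i}$. Each $\alpha_i$ is nontrivial and straight. The path is embedded, since a second common vertex of two of the $\alpha_i$ would allow us to shorten it. In a minimal area diagram the three corners contribute at most $2$ each to~\eqref{eq:GB}, and no other term is positive. So each corner contributes $2$ and all other terms vanish, which means that the diagram is some $T_n$. We fix one such diagram $T_n\to W$ for each triple, and call $n$ the \emph{size} of the triple.

Put $n_0=3r_0+6$, and choose $n_1\geq n_0$ with $\binom{n_1-1}{2}>3n_0^2$.

\begin{lem}\label{lem:triangle}
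If $\Lambda_1,\Lambda_2,\Lambda_3$ have size $n\geq n_0$, then they are walls of a flat $E$, their rows bound a triangle of side $n$ in $E$, and the interior vertices of $T_n$ map into $E$.
\end{lem}

\begin{proof}
The interior of $T_n$ contains a copy of $B_{r_0}$, which is a patch by Lemma~\ref{lem:disc}. So an edge at its centre maps into a flat $E$. By Lemma~\ref{lem:propagate}, every triangle with at least two interior vertices maps into $E$. The map is injective on the links of interior vertices, so on these triangles it agrees with an isomorphism $\T\to E$. These triangles include all vertices of $\alpha_i$ at distance at least $2$ from its ends. Hence $\Lambda_i$ passes through the common side of two adjacent cells of $E$, and so runs along the corresponding row.
\end{proof}

Suppose the rows of three walls $\Lambda_1,\Lambda_2,\Lambda_3$ of $E$ bound a triangle of side at least $n_1$. Let $H_i$ be the halfspace of $\Lambda_i$ that misses the interior cells of this triangle. We call $H_1,H_2,H_3$ a \emph{remote triple} for $E$.

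\begin{lem}\label{lem:remote}
A wall that meets all three halfspaces of a remote triple for $E$ is a wall of $E$.
\end{lem}

The idea is that such a wall forms a tetrahedron with the three given walls, and that the large face must be covered by the other three.

\begin{proof}
For a cell $R$, let $W-R$ be the full subcomplex on the remaining vertices. Let $Y_1,Y_2,Y_3$ be pairwise intersecting convex subcomplexes of $W$ avoiding $R$. Pick a vertex in each $Y_i\cap Y_j$, and join these vertices by a path in each $Y_i$. We obtain a class
$$[Y_1,Y_2,Y_3]\in \mathrm H_1(W-R;\Z/2).$$
It does not depend on the choices, as each $Y_i$ is simply connected and each $Y_i\cap Y_j$ is connected. In particular, it is unchanged by enlarging the $Y_i$, and it vanishes if they have a common vertex. Given four such subcomplexes, the classes of the four triples sum to $0$.

Suppose that $\Lambda$ meets $H_1,H_2,H_3$ but is not a wall of $E$. Let $R$ be an interior cell of the triangle. Then $W_\Lambda$ and the $W_{H_i}$ avoid $R$ and pairwise intersect. The class $[W_{H_1},W_{H_2},W_{H_3}]$ is represented by the boundary of the triangle, and hence by the hexagon around $R$ in $E$. We claim it is nonzero. The link of $R$ is the nerve of the cover of $\partial R$ by the arcs of $R$, all of whose nonempty intersections are contractible. The hexagon is the nerve of a subcover, so it is nontrivial in the homology of the link. Since $W$ is contractible, the Mayer--Vietoris sequence shows that the first homology of the link injects into that of $W-R$. This proves the claim.

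It follows that $[W_\Lambda,W_{H_i},W_{H_j}]\neq0$ for some $i\neq j$. These three subcomplexes have no common vertex, so $W_\Lambda$ is contained in neither $W_{H_i}$ nor $W_{H_j}$. Being connected, it meets $W_{\Lambda_i}$ and $W_{\Lambda_j}$. Thus $\Lambda,\Lambda_i,\Lambda_j$ pairwise cross, and $[W_\Lambda,W_{\Lambda_i},W_{\Lambda_j}]\neq0$. Therefore $R$ is the image of an interior vertex of the diagram $T_n$ fixed for this triple.

For a given pair $i,j$ this leaves at most $n_0^2$ possibilities for $R$. This is clear if $n<n_0$. If $n\geq n_0$, then Lemma~\ref{lem:triangle} gives a flat $E'$ containing all these possibilities and having $\Lambda$ as a wall. Then $E'\neq E$, and Lemma~\ref{lem:three} applies. So the triangle has at most $3n_0^2$ interior cells, contradicting the choice of $n_1$.
\end{proof}

\begin{cor}\label{cor:remote}
If a $0$-cube $v$ chooses all three halfspaces of a remote triple for $E$, then every cube containing $v$ lies in $C(E)$.
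\end{cor}

\begin{proof}
The $0$-cubes choosing $H_1,H_2,H_3$ span a connected subcomplex $U$, which meets $C(E)$. Consider an edge of $C$ at a $0$-cube of $U$, dual to a wall $\Lambda$ other than the $\Lambda_i$. Both halfspaces of $\Lambda$ meet the connected set $H_i$, so $\Lambda$ meets $H_i$ for each $i$. By Lemma~\ref{lem:remote}, $\Lambda$ is a wall of $E$. Thus all edges at $0$-cubes of $U$ are dual to walls of $E$, and following such edges does not leave $C(E)$.
\end{proof}

\begin{prop}\label{prop:ends}
The following hold.
\begin{enumerate}
\item\label{it:finite} There are finitely many orbits of cubes that lie in no $C(E)$.
\item\label{it:disjoint} There is $m$ such that $|h_E(v)|<m$ whenever $E\neq E'$ and $v$ is a $0$-cube of $C(E)\cap C(E')$.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose three walls dual to a cube have size at least $n_1$. By Lemma~\ref{lem:triangle}, some $0$-cube of it chooses a remote triple, so the cube lies in some $C(E)$ by Corollary~\ref{cor:remote}.

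Now let $\Lambda_0,\dots,\Lambda_d$ be the walls dual to a cube in which all triples have size less than $n_1$. Give each diameter in the tree $\Lambda_0$ length $1$. For each $i$, the diameters of $\Lambda_0$ in the cells of $W_{\Lambda_0}\cap W_{\Lambda_i}$ form a subtree. Any two of these subtrees are within distance $n_1$, so by the Helly property their $n_1$-neighbourhoods have a common point. Hence all the $W_{\Lambda_i}$ meet a single ball of radius $n_1+1$ in $W$. There are finitely many orbits of such families of walls.

It follows that $C$ is finite-dimensional, and that there are finitely many orbits of maximal cubes lying in no $C(E)$. This proves~\eqref{it:finite}.

Any $0$-cube $u$ of $C(E)$ with $|h_E(u)|\geq n_1+5$ chooses a remote triple. Indeed, by symmetry assume $h_E(u)>0$, and take a wall in each of the rows $j_i=\lfloor a_i(u)-\frac12\rfloor$. Then $u$ chooses the halfspaces containing the cells with $a_i>j_i$, and the rows bound a triangle of side $j_1+j_2+j_3>n_1$.

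Put $m=n_1+5+5\ell$, and let $v\in C(E)\cap C(E')$ be a $0$-cube with $|h_E(v)|\geq m$. By Corollary~\ref{cor:remote}, every path of length at most $5\ell$ from $v$ stays in $C(E)$. So every wall dual to an edge of such a path is a wall of $E$. Among these are two walls in parallel rows of $E'$ at distance $3$, and a wall in a transverse row of $E'$. Thus $E'=E$ by Lemma~\ref{lem:three}, proving~\eqref{it:disjoint}.
\end{proof}

\section{Proof of virtual specialness}\label{sec:proof}

\begin{thm}\label{thm:main}
Let $G$ act properly and cocompactly on a simply connected $B(6)$ complex. Then $G$ embeds in a virtually compact special group, which is torsion-free if $G$ is. In particular, $G$ virtually embeds in a right-angled Artin group, is linear over $\Z$, and is residually finite.
\end{thm}

The larger group is built in two steps.

\begin{construction}[Enlarging the stabiliser of a flat]\label{con:P}
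Let $P$ be the stabiliser of a flat $E$. Choose a finite index normal subgroup of $P$ that is isomorphic to $\Z^2$ and acts on $E$ by translations, and let $P'$ consist of the $\ell!$-th powers of its elements. A translation preserving each row of direction $i$ permutes the at most $\ell$ walls along each such row, so its $\ell!$-th power acts trivially on $L_i$. Hence the image of $P'$ in $\Aut(L_i)$ is infinite cyclic, and its elements are determined by the amount by which they shift $a_i$.

Choose an integer $M\geq m$ such that, for each $i$, this image contains an element $t_i$ shifting $a_i$ by $M$. Let $t=(t_1,t_2,t_3)\in\Aut(C(E))$, so that
$$h_E\circ t=h_E+3M.$$
Each $g\in P$ permutes the factors $L_i$, and multiplies the three coordinates by a common sign $\varepsilon(g)$, up to additive constants. Since $P'$ is normal, $gtg^{-1}=t^{\varepsilon(g)}$. Thus $\widehat P=\langle t\rangle\rtimes_\varepsilon P$ acts on $C(E)$. This group is virtually $\Z^3$, and is torsion-free if $P$ is.

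The map $(a_1,a_2,a_3)\colon C(E)\to\mathbb R^3$ is proper, and is equivariant for a proper cocompact action of $\widehat P$ on $\mathbb R^3$. So $\widehat P$ acts properly and cocompactly on $C(E)$.
\end{construction}

\begin{construction}[Enlarging the cube complex]\label{con:C}
Let $\widehat G$ be obtained by amalgamating $G$ with $\widehat P_j$ along $P_j$, for $j=1,\dots,s$. Let $\mathcal T$ be its Bass--Serre tree. Call a vertex of $\mathcal T$ \emph{central} if it is a coset of $G$, and \emph{peripheral} if it is a coset of some $\widehat P_j$. Let $\widehat C$ be the quotient of
$$(\widehat G\times_G C)\ \sqcup\ \bigsqcup_j\big(\widehat G\times_{\widehat P_j}C(E_j)\big)$$
that identifies the two points denoted $[g,x]$, for each $g\in\widehat G$ and $x\in C(E_j)$.

Thus $\widehat C$ has a copy of $C$ for each central vertex and a copy of some $C(E_j)$ for each peripheral vertex, glued along convex subcomplexes in the pattern of $\mathcal T$. By~\cite[II.11.1]{BH}, the union over any finite subtree is CAT(0), and is convex in the union over any larger one. Therefore $\widehat C$ is a CAT(0) cube complex in which each of these copies embeds.
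\end{construction}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The action of $\widehat G$ on $\widehat C$ has finitely many orbits of cubes, by Proposition~\ref{prop:ends}\eqref{it:finite} and Construction~\ref{con:P}. To see that it is proper, it suffices to show that each $0$-cube $v$ has finite stabiliser.

The copies containing $v$ form a subtree $\mathcal T_v$ of $\mathcal T$. Consider a peripheral vertex of $\mathcal T_v$. After translating, it corresponds to $C(E)$ where $E=E_j$, and its neighbours correspond to the copies $t^kC$ with $k\in\Z$. If $t^kC$ is not a leaf of $\mathcal T_v$, then $t^{-k}v$ lies in $C(E)\cap C(E')$ for some flat $E'\neq E$. By Proposition~\ref{prop:ends}\eqref{it:disjoint}, this gives $|h_E(v)-3Mk|<m$, which holds for at most one $k$.

So each peripheral vertex of $\mathcal T_v$ has at most one neighbour that is not a leaf. Since central and peripheral vertices alternate, $\mathcal T_v$ has diameter at most $4$. The stabiliser of $v$ acts on $\mathcal T_v$ without inversions, and therefore fixes one of its vertices. It is thus conjugate to the stabiliser of a $0$-cube for the action of $G$ on $C$, or of some $\widehat P_j$ on $C(E_j)$. These are finite by Lemma~\ref{lem:proper} and Construction~\ref{con:P}.

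By Proposition~\ref{prop:relhyp} and Theorem~\ref{thm:Dahmani}, the group $\widehat G$ is hyperbolic relative to the virtually abelian groups $\widehat P_1,\dots,\widehat P_s$. So $\widehat G$ is virtually compact special by Theorem~\ref{thm:special}. It contains $G$, and it is torsion-free if $G$ is, since its vertex groups then are. Finally, a virtually compact special group virtually embeds in a finitely generated right-angled Artin group, and is linear over $\Z$~\cite{HaglundWise}. These properties pass to $G$, and imply residual finiteness.
\end{proof}

\end{document}
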